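# Euler classes of sheaves and families of contact transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Euler class of a family of compact manifolds with values in algebraic $K$-theory. It is built from the category of sheaves and its locally constant objects, and we prove that quantized contact isotopies preserve it. Waldhausen's higher Whitehead torsion thus becomes an obstruction to contact isotopy.

We deduce that if $M$ is compact, simply connected and carries a nowhere vanishing vector field, then $\mathrm{Diff}(M)\to\mathrm{Cont}(S^*M)$ is injective on rational homotopy groups in the concordance stable range. For tori of dimension at least $9$, we obtain infinitely many independent contact mapping classes which are smoothly trivial.

**Contents**

1. Introduction
2. A short review on sheaves and $K$-theory
3. Euler classes of families
4. Torsion of concordances
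5. Quantization of families
6. Invariance of the torsion
7. Applications: simply connected manifolds and tori

## 1 Introduction

The Euler characteristic of a constructible sheaf on a compact manifold is the degree of a homology class, its Euler class. Kashiwara and Schapira [KS14] treat this class and its microlocal refinement as Hochschild classes, and prove that they are compatible with the composition of kernels. They also propose to study the category of sheaves through its noncommutative invariants. Here we apply this point of view to families, where it gives information on groups of transformations.

Let $M$ be a compact connected manifold of dimension $n\ge2$, possibly with boundary, and let $\pi\colon S^*M\to M$ be its cosphere bundle. Denote by $\mathrm{Diff}(M)$ the group of diffeomorphisms of $M$, by $G(M)$ the monoid of its homotopy equivalences, and by $\mathrm{Cont}(S^*M)$ the group of coorientation preserving contact transformations. All maps are the identity near the boundary. Lifting a diffeomorphism to covectors gives an embedding
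$$\mathrm{Diff}(M)\longrightarrow \mathrm{Cont}(S^*M),\qquad f\mapsto f_\#. \tag{1.1}$$
One would like to know how much of the topology of $\mathrm{Diff}(M)$ survives in the larger group.

For surfaces, Giroux and Massot [GM17] describe the contact mapping class group in terms of that of $M$. In high dimension, much of the topology of $\mathrm{Diff}(M)$ comes from concordances and is measured by Waldhausen's Whitehead spectrum $\mathrm{Wh}(M)$. The smooth manifold $S^*M$ tends to forget it, since the product with $S^{n-1}$ multiplies torsion by $\chi(S^{n-1})$, which is zero for even $n$.

Assume that $\pi$ has a section $\nu$. This means that $\partial M\neq\emptyset$ or $\chi(M)=0$. A contact transformation $\varphi$ gives a map $\rho(\varphi)=\pi\circ\varphi\circ\nu$ from $M$ to itself, and $\rho(f_\#)=f$. We get maps
$$\pi_i\bigl(\mathrm{Cont}(S^*M),\mathrm{Diff}(M)\bigr)\xrightarrow{\ \rho\ }\pi_i\bigl(G(M),\mathrm{Diff}(M)\bigr)\xrightarrow{\ \tau\ }\pi_{i+1}\mathrm{Wh}(M),\tag{1.2}$$
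where $\tau$ is the higher Whitehead torsion. Our main result is that *the composition (1.2) is zero* for all $i\ge2$, whatever the fundamental group (see Theorem 6.1, which also treats $i=1$).

The proof runs as follows. The torsion compares two Euler classes of a family of manifolds, one local and one homotopy invariant. Both can be read from the inclusion of locally constant sheaves into all sheaves, and a quantized contact isotopy preserves this inclusion. Microlocalization then shows that the isotopy acts on locally constant sheaves through $\rho$.

As an application, assume that $M$ is simply connected, $i\ge 2$ and $n\ge\max(2i+7,3i+4)$. We prove in Theorem 7.1 that $\rho$ itself is rationally zero. In particular,
$$\pi_{i-1}\mathrm{Diff}(M)\otimes\mathbb Q\longrightarrow\pi_{i-1}\mathrm{Cont}(S^*M)\otimes\mathbb Q\quad\text{is injective,}\tag{1.3}$$
and contact transformations realize the same classes in $\pi_iG(M)\otimes\mathbb Q$ as diffeomorphisms do. The main result also detects classes of finite order. For $n\ge9$, the kernel of $\pi_0\mathrm{Cont}(S^*T^n)\to\pi_0\mathrm{Diff}(S^*T^n)$ contains an infinite direct sum of copies of $\mathbb Z/2$ (Theorem 7.2).

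Let us indicate what we borrow. The description of torsion by a lift of the Euler characteristic along the assembly map is due to Dwyer, Weiss and Williams [DWW03]; see also [RS19]. Its expression through sheaves rests on Efimov's theorem [Ef24] and follows an approach to assembly announced by Bartels, Efimov and Nikolaus. Harr [Har26] treats the classical torsion in this way, and Naef and Safronov [NS24] study its image in Hochschild homology. The quantization is that of Guillermou, Kashiwara and Schapira [GKS12].

Torsion has been applied to Lagrangian and Legendrian submanifolds in [EG98, AK18, AIS26], and Bourgeois [Bo06] detected families of contact structures on $S^*M$ by contact homology. To our knowledge, the vanishing of (1.2) and the injectivity (1.3) are new. We do not treat closed manifolds with $\chi(M)\ne0$, unless a disc is kept fixed.

## 2 A short review on sheaves and $K$-theory

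Categories are $\infty$-categories. We denote by $\mathrm{Sp}$ the category of spectra and by $\mathbb S$ the sphere spectrum. For a manifold or a finite CW complex $X$, we denote by $\mathsf D(X)$ the category of sheaves of spectra, and by
$$\iota_X\colon\mathsf L(X)\hookrightarrow \mathsf D(X)$$
the inclusion of the locally constant sheaves. The category $\mathsf L(X)$ depends only on the homotopy type of $X$. Inverse images are written $u^*$.

Let $p\colon E\to S$ be a trivial bundle whose base and fibre are finite complexes. Then $p^*$ has a left adjoint $p_\sharp$, which commutes with base change. If $S$ is a point and $U\subset E$ is open, then
$$p_\sharp\,\mathbb S_U\simeq\Sigma^\infty_+U.\tag{2.1}$$
A map $u\colon Y\to X$ is *simple* if $u^{-1}(U)\to U$ is a weak homotopy equivalence for every open $U$. For maps of finite simplicial sets, and for PL maps of compact polyhedra, this means that the fibres are contractible [WJR13, §2.1].

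#### $K$-theory

A colimit preserving functor is *strongly continuous* if its right adjoint preserves colimits. Efimov [Ef24] extends nonconnective algebraic $K$-theory to a lax symmetric monoidal functor $K$ on dualizable stable categories and strongly continuous functors. The categories $\mathsf D(X)$ and $\mathsf L(X)$ are dualizable. The functors $p_\sharp$ and, for proper $u$, the functors $u^*$ on sheaves are strongly continuous.

Set $\mathbb K=K(\mathrm{Sp})$. This ring spectrum is connective and $\pi_0\mathbb K=\mathbb Z$.

**Theorem 2.1** ([Ef24]). *For a finite complex $X$ and a dualizable category $\mathcal A$, there is a natural equivalence $K(\mathsf D(X)\otimes\mathcal A)\simeq K(\mathcal A)^X$.*

By induction on the cells of $X$, the product map is therefore an equivalence
$$K(\mathsf D(X))\otimes_{\mathbb K}K(\mathcal A)\xrightarrow{\ \sim\ }K(\mathsf D(X)\otimes\mathcal A).\tag{2.2}$$

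#### Contact isotopies

Let $N$ be a manifold without boundary and $U$ an open ball. Let $(\varphi_s)_{s\in U}$ be a smooth family of contact transformations of $S^*N$, all equal to the identity outside one compact set. The twisted graphs $\Lambda_s\subset\dot T^*(N\times N)$ of the $\varphi_s$ lift uniquely to a conic Lagrangian submanifold $\Lambda\subset\dot T^*(N\times N\times U)$. We write $\mathsf D_\Lambda$ for the sheaves with microsupport in the union of $\Lambda$ and the zero section.

**Theorem 2.2** ([GKS12]).

1. *For every $s\in U$, restriction is an equivalence $\mathsf D_\Lambda(N\times N\times U)\simeq\mathsf D_{\Lambda_s}(N\times N)$.*
2. *Assume $\varphi_{s_0}=\mathrm{id}$, and let $Q$ be the object of $\mathsf D_\Lambda$ with $Q_{s_0}=\mathbb S_\Delta$. Its support is proper over both copies of $N\times U$. Composition with $Q$ is a $\mathsf D(U)$-linear autoequivalence of $\mathsf D(N\times U)$. For $s$ close to $s_0$, the sheaf $Q_s$ is supported near the diagonal.*
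3. *The sheaf $Q$ is simple along $\Lambda$. In particular, $\mu hom(Q,Q\otimes L)|_\Lambda\simeq L|_\Lambda$, naturally in the locally constant sheaf $L$.*

For coefficients in spectra, see [JT24, Ku23, NSh20].

## 3 Euler classes of families

Let $X$ be a finite complex. The dual $\mathsf L(X)^\vee$ is the category of colimit preserving functors $\mathsf L(X)\to\mathrm{Sp}$. We set
$$A(X)=K(\mathsf L(X)^\vee),\qquad A^\%(X)=\mathrm{Hom}_{\mathbb K}\bigl(K(\mathsf D(X)),\mathbb K\bigr).$$
Both are covariant homotopy functors of $X$. In positive degrees, $A(X)$ is Waldhausen's $K$-theory of $X$. By Theorem 2.1, $A^\%(X)\simeq X_+\wedge\mathbb K$.

The functor $\iota_X$ is an object of $\mathsf D(X)\otimes\mathsf L(X)^\vee$, that is, a sheaf on $X$ with values in $\mathsf L(X)^\vee$. This sheaf is locally constant, and its stalk at $x$ is the compact object $L\mapsto L_x$. Hence it is compact. By (2.2), its class defines a map
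$$a_X\colon A^\%(X)\longrightarrow A(X).\tag{3.1}$$
Since $\iota$ is a natural transformation, so is $a$. It is an equivalence when $X$ is a point, and so it is the assembly map. We denote its cofibre by $\mathrm{Wh}(X)$.

**Definition 3.1.** A *family* $E/S$ is a trivial bundle $p\colon E\to S$ over a simplex, with fibre a finite complex. A morphism $E'/S'\to E/S$ is a commutative square $(u\colon E'\to E,\ v\colon S'\to S)$ such that $u$ is simple on each fibre.

To a family corresponds the square of categories
$$\begin{array}{ccc}\mathrm{Sp}=\mathsf L(S)&\xrightarrow{\ p^*\ }&\mathsf L(E)\\ \big\downarrow{\scriptstyle\iota_S}&&\big\downarrow{\scriptstyle\iota_E}\\ \mathsf D(S)&\xrightarrow{\ p^*\ }&\mathsf D(E).\end{array}\tag{3.2}$$
The functor $\iota_S$ identifies $K(\mathsf D(S))$ with $\mathbb K$. The left adjoint $c_E$ of the top arrow is the homotopy colimit over $E$. It is a compact object of $\mathsf L(E)^\vee$.

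**Definition 3.2.** The *Euler class* $\mathrm{eu}(E/S)$ is the point $K(p_\sharp)$ of $\Omega^\infty A^\%(E)$. The *homotopy Euler class* $\mathrm{eu}^h(E)$ is the point $[c_E]$ of $\Omega^\infty A(E)$.

**Lemma 3.3.** *There is a path from $a_E(\mathrm{eu}(E/S))$ to $\mathrm{eu}^h(E)$. The two points and the path are natural for morphisms of families. Together with $a_E$, they depend only on the square (3.2), and $\mathrm{eu}^h(E)$ depends only on its top row.*

*Proof.* Passing to left adjoints in (3.2) gives a morphism $p_\sharp\iota_E\to\iota_Sc_E$. It is an isomorphism, by base change to the points of $S$. The class of its source in $K(\mathsf D(S)\otimes\mathsf L(E)^\vee)\simeq A(E)$ is $a_E(\mathrm{eu}(E/S))$, and the class of its target is $\mathrm{eu}^h(E)$. This gives the path.

A morphism of families induces a morphism of squares. It remains a morphism after passing to left adjoints, provided that the maps $p'_\sharp u^*\to v^*p_\sharp$ and $c_{E'}u^*\to c_E$ are isomorphisms. The second one is, since $u$ is a homotopy equivalence. For the first one, base change reduces us to $S=S'=\mathrm{pt}$, and we apply (2.1) to the generators $\mathbb S_U$. The last assertion is clear from the construction. ∎

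#### Torsion

Consider a diagram of families $(E_\alpha/S_\alpha)_{\alpha\in I}$, a finite complex $M$, and a coherent system $g$ of homotopy equivalences $M\to E_\alpha$. Both $\mathrm{eu}(E_\alpha/S_\alpha)$ and $g_*\mathrm{eu}(M)$ are lifts of $\mathrm{eu}^h(E_\alpha)$ along $a$. Their difference lies in the fibre of $a$, which $g$ identifies with $\Omega\mathrm{Wh}(M)$.

**Definition 3.4.** The resulting map $\tau(E,g)\colon|I|\to\Omega^{\infty+1}\mathrm{Wh}(M)$ is the *torsion* of $(E,g)$.

By Lemma 3.3, a morphism of diagrams compatible with $g$ does not change the torsion.

A fibre bundle $E\to B$ over a finite simplicial complex gives the diagram $(E_\sigma/\sigma)$, indexed by the simplices of $B$. So a fibre homotopy equivalence $g\colon M\times B\to E$ has a torsion, which is natural in $B$.

Now let $M$ be a compact manifold and $D=D^i$. An element of $\pi_i(G(M),\mathrm{Diff}(M))$ is a family $(g_s)_{s\in D}$ such that $g_s$ is a diffeomorphism $f_s$ for $s\in\partial D$. Let $D'$ be a second copy of $D$, and set
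$$B=D'\cup D=S^i,\qquad E=(M\times D')\cup_f(M\times D).\tag{3.3}$$
Let $g\colon M\times B\to E$ be the identity over $D'$ and $(g_s)$ over $D$. Its torsion defines the map $\tau$ of (1.2). Naturality for the pinch map of $B$ shows that $\tau$ is a homomorphism. Note that the definition of $\tau$ does not use the condition at $\partial M$.

## 4 Torsion of concordances

Let $C(M)$ be the group of smooth concordances. These are the diffeomorphisms $F$ of $M\times[0,1]$ which are the identity near $(M\times0)\cup(\partial M\times[0,1])$ and have the form $f\times\mathrm{id}$ near $M\times1$. Let $\mathcal C^{\rm PL}(M)$ be the stable space of PL concordances.

An element $c\in\pi_{i-1}C(M)$ defines a bundle $W$ of $h$-cobordisms over $S^i$. The inclusion of the lower boundary is a fibre homotopy equivalence, and we denote its torsion by $w(c)\in\pi_{i+1}\mathrm{Wh}(M)$. We need to know that $w$ loses no more information than Waldhausen's invariant does.

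**Theorem 4.1.** *For $i\ge1$, the map $w$ is the composition of $\pi_{i-1}C(M)\to\pi_{i-1}\mathcal C^{\rm PL}(M)$ with an isomorphism.*

Let us first recall the results we use. Let $s\mathcal C$ be the category of finite simplicial sets and simple maps. Let $\mathcal S(X)$ be the homotopy fibre at $X$ of the map from $|s\mathcal C|$ to the space of homotopy types. Let $\mathcal R(X)$ be the category of finite retractive simplicial sets over $X$, and $\mathcal R^h(X)$ the subcategory of those which are weakly equivalent to $X$.

**(W1)** [WJR13, Ch. 1 and 3]. The space $|s\mathcal C|$ is equivalent to the space of PL fibrations with compact fibres and of fibrewise simple maps between them. Regarding a bundle of $h$-cobordisms as such a fibration gives $\pi_{i-1}\mathcal C^{\rm PL}(M)\simeq\pi_i\mathcal S(M)$.

**(W2)** [Wa85, §§3.1–3.3]. The forgetful map $|s\mathcal R^h(X^{\Delta^\bullet})|\to\mathcal S(X)$ is an equivalence, and there is a fibre sequence
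$$|s\mathcal R^h(X^{\Delta^\bullet})|\to\Omega|sS_\bullet\mathcal R(X^{\Delta^\bullet})|\to\Omega|hS_\bullet\mathcal R(X^{\Delta^\bullet})|.\tag{4.1}$$
The middle term is a homology theory in $X$, and the last term is Waldhausen's $K$-theory of $X$. The second map is an equivalence when $X$ is a point.

*Proof of Theorem 4.1.* (i) The torsion of the tautological diagram $Y\mapsto Y/\mathrm{pt}$ is a map
$$\mathcal S(X)\longrightarrow\Omega^{\infty+1}\mathrm{Wh}(X).\tag{4.2}$$
We show that it is bijective on $\pi_i$ for $i\ge1$. We may take for $X$ the nerve of a finite poset. Each $X^{\Delta^q}$ is then of the same kind.

For an object $r\colon Y\to X$ of $\mathcal R(X)$, set $\gamma_Y=p_\sharp r^*\colon\mathsf D(X)\to\mathrm{Sp}$, where $p\colon Y\to\mathrm{pt}$. This functor is strongly continuous, and $\gamma_Y(\mathbb S_U)=\Sigma^\infty_+r^{-1}(U)$. Hence $Y\mapsto\gamma_Y/\gamma_X$ sends simple maps to isomorphisms, and pushouts along cofibrations to pushouts. It also commutes with direct images in $X$.

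The $K$-theory of the category of strongly continuous functors $\mathsf D(X)\to\mathrm{Sp}$ maps to $A^\%(X)$, by evaluation. We obtain a natural map $\Omega|sS_\bullet\mathcal R(X)|\to\Omega^\infty A^\%(X)$. Its composition with $a_X$ is induced by $Y\mapsto(\gamma_Y/\gamma_X)\circ\iota_X$. This object of $\mathsf L(X)^\vee$ is the fibrewise suspension spectrum of $Y$, the functor which identifies Waldhausen's $K$-theory with $A(X)$ in positive degrees.

Apply this to $X^{\Delta^\bullet}$ and use the homotopy invariance of $A^\%$ and $A$. We get a morphism from (4.1) to the fibre sequence of $a_X$. On the last terms it is bijective in positive degrees. On the middle terms it is a morphism of homology theories which is an equivalence for a point, hence an equivalence. On the first terms it sends $Y$ to $r_*\mathrm{eu}(Y)-\mathrm{eu}(X)$, together with the null-homotopy of its image given by $X\simeq Y$. This is (4.2), and the five lemma applies.

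(ii) Let $p\colon W\to B=S^i$ be the bundle defined by $c$. Triangulate it, so that $p$ becomes a simplicial PL bundle. For a simplex $\sigma$ of $B$, let $Y_\sigma$ be the nerve of the poset of the simplices of $W$ which map onto $\sigma$. The rule $(\kappa,\sigma')\mapsto\kappa\cap p^{-1}(\sigma')$ defines maps
$$Y_\sigma\to Y_{\sigma'}\quad(\sigma'\subset\sigma),\qquad Y_\sigma\times\mathrm{Sd}\,\sigma\to\mathrm{Sd}\,W_\sigma,$$
where $\mathrm{Sd}$ is the barycentric subdivision. They are simple because $p$ is a fibration [WJR13, §2.7]. We thus have morphisms of diagrams of families
$$Y_\sigma/\mathrm{pt}\longleftarrow(Y_\sigma\times\sigma')/\sigma'\longrightarrow W_{\sigma'}/\sigma',\tag{4.3}$$
indexed by the poset of pairs $\sigma'\subset\sigma$, whose realization is $B$.

The maps (4.3) show that the diagram $(Y_\sigma)$ represents the class of $W$ in $\pi_i\mathcal S(M)$ under (W1). By Lemma 3.3, they also show that $(Y_\sigma)$ and $W$ have the same torsion. The result now follows from (i). ∎

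A concordance $F$ gives a homotopy from its upper end $f$ to the identity. This defines a homomorphism
$$t\colon\pi_{i-1}C(M)\to\pi_i(G(M),\mathrm{Diff}(M)).$$
Let $\epsilon$ be the reflection of $[0,1]$. Then $\bar F=(f^{-1}\times\mathrm{id})\circ\epsilon F\epsilon$ is a concordance with upper end $f^{-1}$.

**Lemma 4.2.** *One has $t(\bar c)=-t(c)$ and $\tau(t(c))=w(c)-w(\bar c)$.*

*Proof.* The homotopy given by $\bar F$ is the inverse of the one given by $F$, whence the first formula.

For the second, use the equality $\epsilon F\epsilon=(f\times\mathrm{id})\circ\bar F$. Among homotopy equivalences, contract the family $\epsilon F\epsilon$ by means of its restriction to $M\times1$, and the family $\bar F$ by means of its restriction to $M\times 0$. The resulting contraction of $f\times\mathrm{id}$ is the one which defines $t(c)$.

The torsion of $\epsilon F\epsilon$ is $w(c)$, since $\epsilon$ gives an isomorphism of bundles. The torsion of $f\times\mathrm{id}$ is $\tau(t(c))$, since $M\times[0,1]\to M$ is simple. We conclude by additivity. ∎

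## 5 Quantization of families

From now on, $M$ is compact and connected of dimension $n\ge2$, and $\nu$ is a section of $\pi$. We consider the condition
$$i\ge2,\quad\text{or}\quad i=1\text{ and }\partial M\neq\emptyset,\quad\text{or}\quad i=1\text{ and }\pi_1(M)\text{ is infinite.}\tag{5.1}$$

**Notation 5.1.** Let $x\in\pi_i(\mathrm{Cont}(S^*M),\mathrm{Diff}(M))$. We represent it by a smooth family $(\varphi_s)_{s\in D}$ such that $\varphi_s=(f_s)_\#$ for $s$ in a collar $V$ of $\partial D$, and $\varphi_{s_0}=\mathrm{id}$ at the base point $s_0\in\partial D$. Define $E\to B$ by (3.3), and let $S^*E$ be its vertical cosphere bundle. Extended by the identity over $D'$, the family becomes an isomorphism of bundles of contact manifolds
$$\varphi\colon S^*M\times B\xrightarrow{\ \sim\ }S^*E.$$
The class $\rho(x)$ is represented by $g=\pi\circ\varphi\circ\nu\colon M\times B\to E$.

When $\partial M\ne\emptyset$, we apply Theorem 2.2 after adding an open collar to $M$.

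**Lemma 5.2.** *Assume (5.1). There is a sheaf $Q$ on $M\times E$, simple along the Lagrangian submanifold $\Lambda$ of $\varphi$, which defines a $\mathsf D(B)$-linear equivalence $\Phi\colon\mathsf D(M\times B)\to\mathsf D(E)$ with $\Phi(\mathbb S)\simeq\mathbb S$. Over $D'$, and over a neighbourhood of $\partial M$ in either factor, $Q$ is the constant sheaf on the diagonal.*

*Proof.* Over $D$, take the kernel $Q$ of Theorem 2.2. The sheaf $\Phi(\mathbb S)$ has its microsupport in the zero section and equals $\mathbb S$ over $s_0$. This gives $\Phi(\mathbb S)\simeq\mathbb S$ over $D$.

Where one of the two variables is near $\partial M$, the manifold $\Lambda$ is the conormal bundle of $\Delta\times D$. There $Q$ is constant in $s$, hence equal to $\mathbb S_\Delta$. In particular $\Phi$ restricts to the compact manifold $M$.

Over $V$, the manifold $\Lambda$ is the conormal bundle of the graph $\Gamma$ of $f$. So $Q$ is locally constant on the complement of $\Gamma$. We claim that it vanishes there. Note that $\Gamma$ has codimension $n\ge2$.

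If $i\ge2$, the complement is connected, and $Q$ vanishes on it over $s_0$. If $i=1$, we must also consider the second endpoint $s_1$ of $D$. When $\partial M\ne\emptyset$, the vanishing near the boundary is enough.

Suppose finally that $M$ is closed and $\pi_1(M)$ is infinite. Consider the connected noncompact covering
$$q\colon Z=(\widetilde M\times\widetilde M)/\pi_1(M)\to M\times M.$$
The kernel $Q_{s_1}$ is a composition of finitely many kernels supported near the diagonal. Each of them lifts to an invariant kernel on $\widetilde M$, so $Q_{s_1}=q_!\widetilde Q$ for some $\widetilde Q$ with compact support. Locally, $\widetilde Q$ is a direct summand of $Q_{s_1}$. It is therefore locally constant on the connected set $Z\setminus q^{-1}(\Gamma_{s_1})$, and it vanishes there because its support is compact. This proves the claim.

Thus, over $V$, the sheaf $Q$ is a locally constant sheaf on $\Gamma$. The isomorphism $\Phi(\mathbb S)\simeq\mathbb S$ identifies it with $\mathbb S_\Gamma$. Hence it glues with $\mathbb S_\Delta$ over $D'$. The remaining properties are local on $B$. ∎

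The next result is the step where microlocalization is essential. An arbitrary family of autoequivalences of $\mathsf L(M)$ need not come from maps of spaces.

**Proposition 5.3.** *The functor $\Phi$ restricts to an equivalence $\vartheta\colon\mathsf L(M\times U)\to\mathsf L(E_U)$ of locally constant sheaves of categories on $B$. There is an isomorphism $g^*\circ\vartheta\simeq\mathrm{id}$, which is the given one on the constant sheaf and is the identity near $\partial M$.*

*Proof.* For $U$ open in $B$, consider the functors
$$\mathsf L(M\times U)\longrightarrow\mathsf D_\Lambda(M\times E_U)\longleftarrow\mathsf L(E_U),$$
both given by inverse image and tensor product with $Q$. By Theorem 2.2 (1), the three terms are locally constant sheaves of categories on $B$. Over $D'$, the two functors are fully faithful and have the same image, since $Q=\mathbb S_\Delta$. As $B$ is connected, the same holds everywhere. Hence there are an equivalence $\vartheta$ and a natural isomorphism
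$$Q\otimes L\simeq Q\otimes\vartheta(L),\tag{5.2}$$
which is the identity for $L=\mathbb S$.

Take the direct image of (5.2) on $E$. The projection formula gives $\Phi(L)\simeq\Phi(\mathbb S)\otimes\vartheta(L)\simeq\vartheta(L)$.

Next, apply $\mu hom(Q,\,\cdot\,)$ to (5.2). The quotient $\Lambda/\mathbb R^+$ is $S^*M\times B$, and its projections to $M\times B$ and $E$ are $\pi$ and $\pi\circ\varphi$. By Theorem 2.2 (3), we get
$$\pi^*L\simeq(\pi\circ\varphi)^*\vartheta(L),$$
naturally in $L$. The inverse image of this isomorphism by $\nu$ is $L\simeq g^*\vartheta(L)$. Near $\partial M$ we have $Q=\mathbb S_\Delta$, and all these isomorphisms are the identity. ∎

## 6 Invariance of the torsion

**Theorem 6.1.** *Let $M$ be a compact connected manifold of dimension at least $2$, with $\partial M\ne\emptyset$ or $\chi(M)=0$. Assume (5.1). Then $\tau(\rho(x))=0$ for all $x\in\pi_i(\mathrm{Cont}(S^*M),\mathrm{Diff}(M))$.*

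*Proof.* We use Notation 5.1 and triangulate $B$. The spectra $A^\%(E_\sigma)$ and $A(E_\sigma)$ form local systems $A^\%_B(E)$ and $A_B(E)$ on $B$.

(i) By Lemma 5.2 and Proposition 5.3, the pair $(\Phi,\vartheta)$ identifies the square (3.2) of $(M\times\sigma)/\sigma$ with that of $E_\sigma/\sigma$, naturally in $\sigma$. On the top rows, this identification agrees with the one given by $g$. By Lemma 3.3, we obtain a commutative square of local systems
$$\begin{array}{ccc}A^\%(M)&\xrightarrow{\ \Phi_*\ }&A^\%_B(E)\\ \big\downarrow{\scriptstyle a}&&\big\downarrow{\scriptstyle a}\\ A(M)&\xrightarrow{\ g_*\ }&A_B(E).\end{array}\tag{6.1}$$
Moreover, $\Phi_*\mathrm{eu}(M)$ is the Euler class of $E$, as a lift of the homotopy Euler class.

The naturality of $a$ gives a second square (6.1), with $g_*$ in place of $\Phi_*$. The difference of the two squares is a morphism from the constant system $A^\%(M)$ to the fibre of $a$. In other words, it is a map
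$$\theta\colon B\longrightarrow\mathrm{Map}\bigl(A^\%(M),\Omega\mathrm{Wh}(M)\bigr).$$
By Definition 3.4,
$$\tau(E,g)\simeq\theta(\mathrm{eu}(M)).\tag{6.2}$$

(ii) Since $\mathbb K$ is connective and $M$ is connected, $\pi_0A^\%(M)=\mathbb Z$. It is generated by the class $[m]$ of any point $m\in M$. Taking the direct image to a point and using (2.1), we find $\mathrm{eu}(M)=\chi(M)\,[m]$ in this group. Therefore
$$\tau(E,g)=\chi(M)\,\theta([m]).\tag{6.3}$$
This proves the theorem when $\chi(M)=0$.

(iii) If $\partial M\ne\emptyset$, choose $m\in\partial M$. Near $m$, the functor $\Phi$, the map $g$ and the isomorphism of Proposition 5.3 are the identity. So both squares (6.1) receive a morphism from the corresponding square for the family $\{m\}\times B$, compatibly with their common sides. Hence $\theta([m])$ factors through $\Omega\mathrm{Wh}(\{m\})=0$. ∎

## 7 Applications: simply connected manifolds and tori

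In this section we assume that $i$ lies in the concordance stable range:
$$n\ge\max(2i+7,\,3i+4).\tag{7.1}$$
Let $\mathrm{Wh}^{\rm Diff}(M)$ be the cofibre of $\Sigma^\infty_+M\to A(M)$, and let $\widetilde{\mathrm{Diff}}(M)$ be the group of block diffeomorphisms. We shall use the following results.

**(T1)** [Ig88, WJR13]. There is an isomorphism $\pi_{i-1}C(M)\simeq\pi_{i+1}\mathrm{Wh}^{\rm Diff}(M)$, natural for embeddings of codimension zero. The map to PL concordances corresponds to $\mathrm{Wh}^{\rm Diff}(M)\to\mathrm{Wh}(M)$, whose fibre is $M_+\wedge\mathrm{Wh}^{\rm Diff}(\mathrm{pt})$. The spectrum $\mathrm{Wh}^{\rm Diff}(\mathrm{pt})$ is $2$-connected.

**(T2)** [Hat78, §2]. The map $\pi_{i-1}C(M)\to\pi_i(\widetilde{\mathrm{Diff}}(M),\mathrm{Diff}(M))$ is onto after inverting $2$.

**(T3)** [Go86]. Let $LX$ be the free loop space of $X$. For simply connected $X$, the natural trace $A(X)\to C_*(LX;\mathbb Q)^{hS^1}$ is a rational equivalence on reduced parts.

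**(T4)** [FH78, Ig02]. The group $\pi_{i-1}\mathrm{Diff}(D^n)\otimes\mathbb Q$ is zero unless $n$ is odd and $4\mid i$. In that case it has dimension one and is detected by the Igusa–Klein torsion $\tau^{IK}\in H^i(S^i;\mathbb R)$.

#### Simply connected manifolds

**Theorem 7.1.** *Let $M$ be compact and simply connected, with $\partial M\neq\emptyset$ or $\chi(M)=0$. Let $i\ge2$ satisfy (7.1). Then the map $\rho$ of (1.2) is rationally zero. Consequently:*

(a) *the map $\pi_{i-1}\mathrm{Diff}(M)\otimes\mathbb Q\to\pi_{i-1}\mathrm{Cont}(S^*M)\otimes\mathbb Q$ is injective;*

(b) *the groups $\pi_i\mathrm{Diff}(M)\otimes\mathbb Q$ and $\pi_i\mathrm{Cont}(S^*M)\otimes\mathbb Q$ have the same image in $\pi_iG(M)\otimes\mathbb Q$.*

*Proof.* Assertions (a) and (b) follow from the first one by the long exact sequences of the two pairs. Let $x$ be as in Notation 5.1 and set $y=\rho(x)$. We shall replace $x$ by a positive multiple whenever convenient.

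(i) Let $T$ be the vertical tangent bundle of $E$. The vertical tangent bundle of $S^*E$ is stably $\pi^*(T\oplus T)$. Restricting the differential of $\varphi$ to the image of $\nu$, we obtain
$$2\,(g^*T-TM)=0\quad\text{in }KO^0\bigl(M\times D,\partial(M\times D)\bigr).$$
Up to sign, $g^*T-TM$ is the bundle underlying the normal invariant of $y$. Since $G/O\to BO$ is a rational equivalence, this normal invariant has finite order.

The group $\pi_i(G(M),\widetilde{\mathrm{Diff}}(M))$ is the smooth structure group of $M\times D$ relative to its boundary. As $M$ is simply connected, the surgery exact sequence shows that the normal invariant has finite kernel on it. So we may assume that $y$ is zero in this group. By (T2), we may then assume that $y=t(c)$ with $c\in\pi_{i-1}C(M)$.

(ii) Set $d=c-\bar c$. By Lemma 4.2 and Theorem 6.1,
$$t(d)=2y,\qquad w(d)=0.$$
By Theorem 4.1 and (T1), the class $d$ comes from $M_+\wedge\mathrm{Wh}^{\rm Diff}(\mathrm{pt})$.

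Rationally, $\mathrm{Wh}^{\rm Diff}(\mathrm{pt})$ is the connected cover $\mathbb K_{\ge1}$. The trace is null on $\mathbb K_{\ge1}$, because $\mathbb Q^{hS^1}$ has no homotopy in positive degrees. By naturality of assembly, the trace is also null on $M_+\wedge\mathbb K_{\ge1}$. By (T3), the rational image of $M_+\wedge\mathbb K_{\ge1}$ in $A(M)$ thus lies in the summand $A(\mathrm{pt})$.

Hence a multiple of $d$ comes from a disc $D^n\subset M$. We may therefore assume that $y$ is the image of some
$$z\in\pi_i(G(D^n),\mathrm{Diff}(D^n))=\pi_{i-1}\mathrm{Diff}(D^n).$$

(iii) By (T4), it remains to treat the case where $n$ is odd and $4\mid i$. If $M$ has a boundary, we extend the family by the identity to the double of $M$, so that the fibres of $p\colon E\to B$ are closed. The transfer formula of [Ig08] reads
$$\tau^{IK}(S^*E/B)=\chi(S^{n-1})\,\tau^{IK}(E/B)+p_!\bigl(e(T)\cup\tau^{IK}(S^*E/E)\bigr).$$
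The left side vanishes, since $S^*E\to B$ is a trivial smooth bundle. As $n$ is odd, the real Euler class $e(T)$ is zero and $\chi(S^{n-1})=2$. Hence $\tau^{IK}(E/B)=0$.

By additivity, $\tau^{IK}(E/B)$ is the torsion of the disc bundle defined by $z$, as in [Eb21]. So $z$ has finite order by (T4). ∎

#### Tori

**Theorem 7.2.** *For $n\ge9$, the kernel of $\pi_0\mathrm{Cont}(S^*T^n)\to\pi_0\mathrm{Diff}(S^*T^n)$ contains an infinite direct sum of copies of $\mathbb Z/2$, formed by lifts of diffeomorphisms of $T^n$.*

*Proof.* By [Hat78, §4], the group $\pi_0C(T^n)$ is the $\mathbb Z/2$-vector space with basis $\mathbb Z^n\setminus\{0\}$, and $c\mapsto\bar c$ acts on this basis by $v\mapsto-v$. Choose one vector in each pair $\{v,-v\}$, and let $H$ be their span. Then $c\mapsto c-\bar c$ is injective on $H$.

Let $c\in H$, with upper end $f$, and assume that $f_\#$ is contact isotopic to the identity. By Theorem 6.1, some homotopy from $f$ to the identity has zero torsion. Two such homotopies differ by an element of $\pi_1G(T^n)=\mathbb Z^n$, and these elements are realized by loops of translations. So all such homotopies define the same class in $\pi_1(G(T^n),\mathrm{Diff}(T^n))$, namely $t(c)$.

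By Lemma 4.2, $w(c-\bar c)=0$. In this degree $w$ is injective, by Theorem 4.1 and the connectivity statement in (T1). Hence $c=0$. Thus $H$ embeds in $\pi_0\mathrm{Cont}(S^*T^n)$.

It remains to find an infinite subgroup of $H$ which is smoothly trivial. Since the maps $f$ are homotopic to the identity, $c\mapsto[df]$ is a homomorphism $H\to[T^n,GL_n(\mathbb R)]$. Its target is finitely generated and virtually nilpotent, so its image is finite.

For $c$ in its kernel, $f_\#$ is smoothly isotopic to $f\times\mathrm{id}$ on $T^n\times S^{n-1}$. This is the upper end of the concordance $c\times\mathrm{id}$. By the product formula [Hat78, Appendix I], the class of this concordance is the image of $\chi(S^{n-1})\,c$, which is zero since $2c=0$. ∎

#### Final remarks

The map (1.1) factors through the group of symplectic transformations of $T^*M$ which are homogeneous at infinity. The injectivity statements above therefore hold for this group as well.

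For a closed manifold with $\chi(M)\ne0$, our argument stops at two places. There is no section $\nu$ to produce the map $g$, and the term $\theta([m])$ in (6.3) does not disappear. This term measures the torsion of the family of Legendrian spheres $\varphi_s(S^*_mM)$, and we do not know whether it always vanishes.

Theorem 6.1 holds for every fundamental group. To extend Theorem 7.1 in the same way, one would also have to control the surgery obstruction groups of $\pi_1(M)$. This asks for a Hermitian version of the Euler class of Section 3.
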